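\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{geometry}

\title{Non-lifted cohomology for infinitely many Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand \A {\mathbb A}
\newcommand \C {\mathbb C}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\newcommand \F {\mathbb F}
\newcommand \PP {\mathbb P}
\renewcommand \O {\mathcal{O}}
\newcommand{\prim}{\mathfrak{p}}
\newcommand{\Autf}{{\cal A}}
\newcommand \SL {\operatorname{SL}}
\newcommand \GL {\operatorname{GL}}
\newcommand \PGL {\operatorname{PGL}}
\newcommand \Aut {\operatorname{Aut}}
\newcommand \Sym {\operatorname{Sym}}
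\newcommand \nl {\operatorname{nl}}

\begin{document}\maketitle

\begin{abstract}
Let $\O_K$ be the ring of integers of an imaginary quadratic field $K$. In nearly all computed cases, the cuspidal cohomology of $\SL(2,\O_K)$ is exhausted by twisted base change and automorphic induction. We show that there are infinitely many exceptions, already for trivial coefficients. Besides giving an explicit family, we prove that non-lifted classes exist for $\gg X^{11/24-\delta}$ fields of absolute discriminant at most $X$, for every $\delta>0$. We also show that for infinitely many $K$ the non-lifted eigenforms make up more than one Galois orbit, even up to twists and the automorphism of $K$. The analogue of Maeda's conjecture for these forms is therefore false. The classes come from quadratic points on the $j$-line and on a Shimura curve.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

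When a semisimple Lie group has discrete series representations, the trace formula produces cuspidal cohomology for its arithmetic subgroups in abundance. The group $\SL(2,\C)$ has none, and the systematic sources of cohomology are then the functorial lifts from other groups. We are concerned with the classes that these lifts do not explain.

Let $K$ be an imaginary quadratic field with ring of integers $\O_K$ and discriminant $D_K$, and put $E_n=\Sym^n\otimes\overline{\Sym}{}^n$. The space $H^1_{\rm cusp}(\SL(2,\O_K),E_n)$ has a subspace $H^1_{\rm bc}$ coming from twists of base changes of elliptic modular forms. It has another subspace $H^1_{\rm CM}$ coming from Hecke characters of quadratic extensions of $K$. Their dimensions were determined by Finis, Grunewald and Tirao \cite{FGT}. A Hecke eigenclass outside $H^1_{\rm bc}+H^1_{\rm CM}$ is called {\em non-lifted}, or genuine.

Such classes are scarce. Calegari and Mazur \cite{CM} found none for $\Q(\sqrt{-2})$, and the computations of \cite{FGT} for ten fields produced two instances. Rahm and \c{S}eng\"un \cite{RS} examined $4986$ spaces belonging to $186$ fields and met non-lifted classes in $29$ of them. See \cite{RT} for higher levels and \cite{Sengun} for a survey. To our knowledge, only finitely many examples of level one are on record. The following problems present themselves.
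\begin{itemize}
\item[A:] Do infinitely many of the groups $\SL(2,\O_K)$ have non-lifted cohomology?
\item[B:] If so, how frequent are these fields $K$?
\item[C:] The computed non-lifted spaces are very small, and suggest an analogue of Maeda's conjecture (cf.\ \cite{RS}). For given $K$ and $n$, are any two non-lifted eigenforms related by twisting, by Galois conjugation of the eigenvalues and by the automorphism of $K$?
\end{itemize}
We settle Problems A and C and give a lower bound for Problem B. The results are stated in Section \ref{results}, and Section \ref{questions} lists what remains open.

\subsection{Results}\label{results}

We work with trivial coefficients, and write
\begin{equation}
\nl(K)=\dim H^1_{\rm cusp}(\SL(2,\O_K),\C)\big/\left(H^1_{\rm bc}+H^1_{\rm CM}\right).
\end{equation}
Problem A has a completely explicit answer.

\begin{theorem}\label{explicit}
Let $m>5$ be an integer divisible by $5$ and prime to $6$, and let
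\[
K=\Q\left(\sqrt{864^2-m^6}\right).
\]
Then $\nl(K)\ge 2$. Infinitely many distinct fields arise in this way.
\end{theorem}

The first of these fields is $\Q(\sqrt{-243394129})$. The classes belong to an elliptic curve with $j$-invariant $864+\sqrt{864^2-m^6}$. If $m$ is a square, this curve can be chosen with good reduction everywhere, and we obtain a newform for $\GL(2)$ of level one and trivial character.

Elliptic curves with good reduction everywhere over infinitely many quadratic fields have long been known, see \cite{Rohrlich,Setzer,Takeshi}. Those with rational $j$-invariant, which were studied by Setzer \cite{Setzer}, give only lifted classes. What is needed for Theorem \ref{explicit} is that the field be imaginary and that the curve not be geometrically isogenous to its conjugate.

The cusp of the $j$-line forces $j$ to be integral, which is a severe restriction in an imaginary quadratic field. A compact Shimura curve imposes no such restriction and gives many more fields.

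\begin{theorem}\label{count}
For every $\delta>0$ we have
\[
\left|\{\,K \ :\ |D_K|\le X,\ \nl(K)\ge 2\,\}\right|\gg_\delta X^{11/24-\delta},\qquad X\to\infty.
\]
\end{theorem}

The exponent is $\frac12\left(\frac12+\frac14+\frac16\right)$, where $2$, $4$ and $6$ are the orders of the elliptic points of the curve. The same construction gives a negative answer to Problem C.

\begin{theorem}\label{maeda}
There are infinitely many $K$ such that $H^1_{\rm cusp}(\SL(2,\O_K),\C)$ receives contributions from two non-lifted automorphic representations that are not related by any combination of twisting, conjugation by $\Aut(\C)$ and the automorphism of $K$. These fields satisfy $\nl(K)\ge 4$.
\end{theorem}

Let us indicate the method and its antecedents. A point of a modular curve carries a projective Galois representation. At a good prime, this representation is unramified as soon as the point meets each elliptic point with a multiplicity divisible by its order. This principle is familiar from \cite{Beckmann,DG}. For a quadratic point, it asks that certain values of the minimal polynomial be perfect powers. When there are only three special points, these values can be prescribed freely, much as in the constructions of unramified extensions of quadratic fields in \cite{Yamamoto}.

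The primes $2$ and $3$, where the Shimura curve has bad reduction, are handled by approximating a rational CM point. At the two primes above $5$ we impose one ordinary and one supersingular reduction. This excludes base change, and it also provides the large residual image needed for the modularity theorems of Caraiani and Newton \cite{CN}. The abelian surfaces that occur need not be defined over $K$. They are, however, defined over a multiquadratic field, and we descend from there in the manner of Ribet's treatment of $\Q$-curves \cite{Ribet}. Individual non-lifted Bianchi forms of higher level attached to surfaces with quaternionic multiplication were found in \cite{Schembri}, see also \cite{CDPSV}.

\subsection{Questions}\label{questions}

We prove no upper bound in Problem B, and we do not claim that $11/24$ is the true exponent.

\begin{question}
Do the fields with $\nl(K)>0$ have density zero? Is $\nl(K)$ bounded independently of $K$?
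\end{question}

Our constructions depend on families of abelian varieties and give nothing for $n>0$. In particular, they do not bear on the question raised in \cite{FGT} about a fixed field and growing $n$.

\begin{question}
Are there infinitely many pairs $(K,n)$ with $n>0$ for which $H^1_{\rm cusp}(\SL(2,\O_K),E_n)$ contains non-lifted classes?
\end{question}

\section{Automorphic preliminaries}\label{prelim}

This section translates the problem into the language of automorphic representations and collects the modularity results that we use. For a field $F$ we write $G_F$ for its absolute Galois group and $\varepsilon$ for the $\ell$-adic cyclotomic character. We fix isomorphisms $\overline{\Q}_\ell\simeq\C$. Only $\ell=5$ and $\ell=7$ will occur.

\subsection{Non-lifted representations}

Let $F$ be an imaginary CM field. A cuspidal automorphic representation of $\GL(2,\A_F)$ is said to have {\em weight zero} if it is cohomological for the trivial coefficient system. Let $\Autf(K)$ be the set of weight zero representations $\Pi$ of $\GL(2,\A_K)$ such that every finite component $\Pi_v$ is a character twist of an unramified principal series representation. We call $\Pi$ {\em non-lifted} if it is neither a twist of a base change from $\Q$ nor automorphically induced from a quadratic extension of $K$.

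By \cite[Section 4.1]{FGT}, the space $H^1_{\rm cusp}(\SL(2,\O_K),\C)$ is the direct sum of the contributions of the twist classes in $\Autf(K)$. By the dimension formula given there, a class that is not automorphically induced contributes exactly one dimension. This gives:

\begin{proposition}\label{dictionary}
The number $\nl(K)$ is the number of twist classes of non-lifted representations in $\Autf(K)$.
\end{proposition}

For $\Pi\in\Autf(K)$ and a finite place $v$, let $\theta_v$ be the quotient of the two Satake parameters of an unramified twist of $\Pi_v$. It is well defined up to inversion and is unchanged if $\Pi$ is twisted. Put
\begin{equation}
k_v(\Pi)=\bigcap_{n\ge1}\Q(\theta_v^n).
\end{equation}
Suppose that a power of $\theta_v$ is the quotient of the Frobenius eigenvalues of an elliptic curve over a finite field. Then $k_v(\Pi)=\Q$ if the curve is supersingular, and $k_v(\Pi)$ is its imaginary quadratic endomorphism algebra if it is ordinary.

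Write $\Pi^c$ for the conjugate of $\Pi$ under the automorphism of $K$.

\begin{lemma}\label{separate}
Let $5=\prim\bar\prim$ be split in $K$, and let $\Pi\in\Autf(K)$ be such that $k_\prim(\Pi)=\Q$ and $k_{\bar\prim}(\Pi)$ is quadratic. Then $\Pi$ is not a twisted base change, and $\Pi^c$ is not a twist of $\Pi$. The unordered pair $\{k_\prim(\Pi),k_{\bar\prim}(\Pi)\}$ is invariant under twisting, under $\Aut(\C)$ and under $\Pi\mapsto\Pi^c$.
\end{lemma}

{\em Proof.} If $\Pi$ is a twisted base change, then $\Pi^c$ is a twist of $\Pi$, and the latter property implies $\theta_\prim=\theta_{\bar\prim}^{\pm1}$. This proves the first two assertions. An element of $\Aut(\C)$ replaces each $\theta_v$ by its conjugate and maps every quadratic field onto itself. Passing to $\Pi^c$ interchanges the two fields. \qed

\subsection{Galois representations}

To a weight zero representation $\Pi$ over $F$ are attached semisimple representations $R_\ell(\Pi):G_F\to\GL(2,\overline{\Q}_\ell)$, see \cite{HLTT,Scholze}. We use the dual of the customary normalization, so that $\det R_\ell(\Pi)=\varepsilon$ if $\Pi$ has trivial central character. A Galois representation of this form will be called {\em automorphic}. This property is preserved under twisting by characters of finite order.

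\begin{lemma}\label{local}
Let $v\nmid\ell$. Suppose that the projectivization of $R_\ell(\Pi)$ is unramified at $v$, and that the quotient $\theta$ of the eigenvalues of a Frobenius element has absolute value $1$. Then $\Pi_v$ is a twist of an unramified principal series representation, and $\theta_v=\theta^{\pm1}$. If $R_\ell(\Pi)$ is itself unramified at $v$, so is $\Pi_v$.
\end{lemma}

{\em Proof.} By Varma's theorem \cite{Varma}, the Langlands parameter of $\Pi_v$ and the Weil-Deligne representation of $R_\ell(\Pi)$ at $v$ have the same semisimplification, up to duality and an unramified twist. Since inertia acts by scalars, this semisimplification is a sum of two characters with unramified quotient. The quotient is unitary, so $\Pi_v$ is not a special representation. \qed

\medskip
We shall use solvable descent in the following form \cite[Proposition 6.5.13]{ACC}.

\begin{theorem}\label{descent}
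Let $F'/F$ be a solvable Galois extension of imaginary CM fields and let $\rho:G_F\to\GL(2,\overline{\Q}_\ell)$ be continuous. If $\rho|_{G_{F'}}$ is irreducible and automorphic, then $\rho$ is automorphic.
\end{theorem}

The next theorem consists of special cases of two results of Caraiani and Newton \cite[Proposition 6.1.5 and Theorem 5.2]{CN}. The first of them is a variant of a result of Allen, Khare and Thorne \cite{AKT}. We refer to \cite{CN} for the term ``decomposed generic''.

\begin{theorem}\label{lifting}
Let $F$ be an imaginary CM field and let $\sigma:G_F\to\GL(2,\Z_5)$ be continuous and unramified almost everywhere, with $\det\sigma=\varepsilon$. Assume that the reduction $\bar\sigma:G_F\to\GL(2,\F_5)$ is surjective and decomposed generic.
\begin{enumerate}
\item Let $\Sigma$ be a set of places of $F$ above $5$. There are a solvable CM extension $F'/F$ and a modular elliptic curve $E$ over $F'$ with the following properties. The restriction $\bar\sigma|_{G_{F'}}$ is surjective, decomposed generic and isomorphic to $E[5]$. The curve $E$ has good reduction above $5$, which is ordinary exactly at the places above $\Sigma$.
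\item Suppose that $\sigma$ is potentially Barsotti-Tate at all places above $5$. Suppose also that there is a weight zero representation $\Pi$ over $F$ with trivial central character, unramified above $5$, such that $R_5(\Pi)$ lifts $\bar\sigma$ and is potentially ordinary at exactly the same places above $5$ as $\sigma$. Then $\sigma$ is automorphic.
\end{enumerate}
\end{theorem}

The remaining hypotheses of [loc.\ cit.] follow from surjectivity. Indeed, $F(\zeta_5)/F$ has degree four and $\bar\sigma(G_{F(\zeta_5)})=\SL(2,\F_5)$. The field cut out by the projectivization of $\bar\sigma$ has group $\mathfrak{S}_5$ and so does not contain $\zeta_5$. In Part 1 one takes $F'$ linearly disjoint from the field cut out by $\bar\sigma$.

\begin{proposition}\label{modular}
Let $L$ be an imaginary abelian extension of $\Q$, unramified at $5$. Let $\sigma:G_L\to\GL(2,\Z_5)$ be continuous and unramified almost everywhere, with $\det\sigma=\varepsilon$. Assume that for each $w\,|\,5$ the restriction $\sigma|_{G_{L_w}}$ is, up to a twist of order at most two, the Tate module of a $5$-divisible group of dimension one over $\O_{L_w}$. Assume also that one of these groups is ordinary and another is supersingular. Then $\bar\sigma$ is surjective and $\sigma$ is automorphic.
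\end{proposition}

{\em Proof.} Since $L$ is unramified at $5$, the projective image of inertia contains an element of order $4$ at an ordinary place and an element of order $6$ at a supersingular place \cite[\S1]{Serre72}. No proper subgroup of $\PGL(2,\F_5)\simeq\mathfrak{S}_5$ has elements of both orders. Hence the image of $\bar\sigma$ contains $\SL(2,\F_5)$. As the determinant is surjective, so is $\bar\sigma$. For a field that is Galois over $\Q$, an image containing $\SL(2,\F_5)$ implies decomposed genericity \cite[Lemma 2.3]{AN}.

Apply Part 1 of Theorem \ref{lifting} with $\Sigma$ the set of ordinary places. The resulting curve $E$ over $F'$ has no complex multiplication, so it belongs to a weight zero representation with trivial central character. By Lemma \ref{local} for $\ell=7$, this representation is unramified above $5$. Part 2 shows that $\sigma|_{G_{F'}}$ is automorphic, and Theorem \ref{descent} completes the proof. \qed

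\section{Elliptic curves}\label{elliptic}

Here we prove Theorem \ref{explicit}. The argument also serves as a model for the next section.

Let $j=864+\sqrt{864^2-m^6}$. Since $m\ge25$, the field $K=\Q(j)$ is imaginary, and
\begin{equation}
j+\bar j=1728,\qquad j\bar j=m^6.
\end{equation}
As $m$ is prime to $1728$, the ideals $(j)$ and $(j-1728)=(\bar j)$ are prime to each other and to $6$. Each of them is therefore the sixth power of an ideal. Moreover, every prime divisor of $m$ splits in $K$. Letting $m$ be divisible by more and more primes, we see that infinitely many fields occur.

Consider the curve
\begin{equation}
E:\quad y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac{1}{j-1728},
\end{equation}
which has invariant $j$ and discriminant $\Delta=j^2(j-1728)^{-3}$. It has good reduction at all places $v\nmid m$. For $v\,|\,m$ the residue characteristic is at least $5$, the invariant $j$ is integral, and $6$ divides $v(\Delta)$. So $E$ or a quadratic twist of $E$ has good reduction over $K_v$. If $m$ is a square, then $12$ divides $v(\Delta)$ and no twist is needed.

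Write $5=\prim\bar\prim$ with $j\equiv0\pmod\prim$ and $j\equiv1728\pmod{\bar\prim}$. The reduction is supersingular at $\prim$. At $\bar\prim$ it is ordinary, with endomorphism algebra $\Q(\sqrt{-1})$. By Proposition \ref{modular} there is a weight zero representation $\Pi$ with $R_5(\Pi)\simeq V_5(E)$. (A recent preprint \cite{OpenAI} states the modularity of all elliptic curves over imaginary quadratic fields. We do not need it.) Comparing traces, we also have $R_7(\Pi)\simeq V_7(E)$.

Lemma \ref{local} now shows that $\Pi\in\Autf(K)$, with $k_\prim(\Pi)=\Q$ and $k_{\bar\prim}(\Pi)=\Q(\sqrt{-1})$. The image of Galois on $E[5]$ is not solvable, so $\Pi$ is not automorphically induced. By Lemma \ref{separate}, the representations $\Pi$ and $\Pi^c$ are non-lifted and are not twists of each other. Proposition \ref{dictionary} gives $\nl(K)\ge2$. \qed

\section{The Shimura curve of discriminant six}\label{shimura}

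In this section we attach non-lifted representations to quadratic points of a Shimura curve that satisfy a list of conditions. The points themselves are constructed in Section \ref{points}.

\subsection{The curve and its coverings}

We recall some standard facts, for which see \cite{Buzzard,Elkies,Jordan,Ohta}. Let $B$ be the quaternion algebra over $\Q$ of discriminant $6$ and $\O_B$ a maximal order. A {\em QM surface} is an abelian surface $A$ with an action of $\O_B$. Over a number field $F$ it has potentially good reduction everywhere. For $\ell\ge5$ its Tate module is the sum of two copies of a representation
\[
\sigma_{A,\ell}:G_F\to\GL(2,\Z_\ell),\qquad \det\sigma_{A,\ell}=\varepsilon.
\]
These representations form a compatible system. Their images are open unless $A$ is geometrically isogenous to the square of a CM elliptic curve, in which case they are solvable.

Let $S$ be the coarse moduli curve of QM surfaces over $\Q$. By a theorem of Jordan \cite[Theorem 1.1]{Jordan}, a point of $S(F)$ is represented by a QM surface over $F$ if $F$ splits $B$. This is the case when $\sqrt{-1}\in F$.

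Let $W\simeq(\Z/2\Z)^2$ be the Atkin-Lehner group and put $S^*=S/W$. Then $S^*(\C)$ is the quotient of the upper half plane by the triangle group of type $(2,4,6)$. We identify $S^*$ with $\PP^1_\Q$ by the coordinate $t$ that places the elliptic points as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$t$ & $0$ & $1$ & $\infty$\\
\hline
order & $4$ & $2$ & $6$\\
CM field & $\Q(\sqrt{-1})$ & $\Q(\sqrt{-6})$ & $\Q(\sqrt{-3})$\\
behavior of $5$ in the CM field & split & split & inert\\
\hline
\end{tabular}
\end{center}
The curve $S$ is geometrically connected, and $S\to S^*$ is branched only over these three points. Therefore
\begin{equation}\label{funcfield}
\Q(S)=\Q\left(t,\sqrt{c_0t},\sqrt{c_1(t-1)}\right)
\end{equation}
for some $c_0,c_1\in\Q^\times$.

The curve $S^*$ is the canonical model of the Shimura curve for the group $B^\times/\Q^\times$ and the level
\[
{\cal K}=B_2^\times/\Q_2^\times\times B_3^\times/\Q_3^\times\times\prod_{\ell\ge5}\PGL(2,\Z_\ell).
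\]
The curves of smaller level form a ${\cal K}$-torsor over the complement of the elliptic points. For a field $F$ of characteristic zero and $t\in F\setminus\{0,1\}$, the fiber over $t$ thus gives homomorphisms
\[
r_{t,\ell}:G_F\to\PGL(2,\Z_\ell),\qquad \ell\ge5,
\]
which are well defined up to conjugacy. If $A$ is a QM surface over a finite extension $F'$ of $F$ that lies above $t$, then $r_{t,\ell}|_{G_{F'}}$ is the projectivization of $\sigma_{A,\ell}$.

The kernel of $\PGL(2,\Z_\ell)\to\PGL(2,\F_\ell)$ is torsion-free. We note two consequences. First, inertia at a place $v\nmid\ell$ has finite image under $r_{t,\ell}$, by potentially good reduction. So $r_{t,\ell}$ is unramified at $v$ if its reduction modulo $\ell$ is. Secondly, let $S_\ell\to S^*$ be the covering that belongs to the quotient
\[
H_\ell=W\times\PGL(2,\F_\ell)
\]
of ${\cal K}$. The stabilizers of its points above $0$, $1$, $\infty$ have orders $4$, $2$, $6$ and inject into $\PGL(2,\F_\ell)$. The components of $S_\ell(\C)$ are uniformized by torsion-free groups and have genus at least two.

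\subsection{Ramification}

Let $F$ be a finite extension of $\Q_p$ with normalized valuation $v$. If $t\in F\setminus\{0,1\}$ reduces to $0$, $1$ or $\infty$, its {\em multiplicity} is $v(t)$, $v(t-1)$ or $-v(t)$, respectively. We call $t$ {\em regular} if it reduces to none of these points, or if its multiplicity is divisible by the order of the elliptic point to which it reduces.

\begin{lemma}\label{tame}
Let $p,\ell\ge5$ be distinct primes.
\begin{enumerate}
\item If $t$ does not reduce to an elliptic point, the fiber of $S_\ell$ over $t$ is unramified. If it reduces with multiplicity $n$ to an elliptic point of order $e$, the images of inertia in $H_\ell$ and in $\PGL(2,\F_\ell)$ have order $e/\gcd(e,n)$. In particular, if $t$ is regular, then $r_{t,\ell}$ and the fiber of $S$ over $t$ are unramified.
\item If $t$ reduces to an elliptic point with CM field $k$, the potential reduction of a QM surface above $t$ is isogenous over $\overline{\F}_p$ to the square of the reduction of an elliptic curve with complex multiplication by $k$.
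\end{enumerate}
\end{lemma}

{\em Proof.} The moduli problem provides a smooth projective model ${\cal S}_\ell$ of $S_\ell$ over $\Z_p$ with an action of $H_\ell$. As the components have genus at least two, the action is generically free on the special fiber as well. The stabilizer of a point of ${\cal S}_\ell(\overline{\F}_p)$ with underlying surface $A$ is a quotient of a finite subgroup of $C^\times/\Q^\times$, where $C={\rm End}_{\O_B}(A)\otimes\Q$. The algebra $C$ is an imaginary quadratic field or a definite quaternion algebra over $\Q$. So the elements of such a subgroup have order $1$, $2$, $3$, $4$ or $6$, and all stabilizers have order prime to $p$.

Over the Witt vectors of $\overline{\F}_p$, the action of a stabilizer on the completed local ring can therefore be linearized. The stabilizer is cyclic, of order $e$ say, and the quotient map is $u\mapsto u^e$ for a suitable parameter $u$. Hence ${\cal S}_\ell/H_\ell$ is smooth, and the branch locus consists of three disjoint sections. This identifies the quotient with $\PP^1_{\Z_p}$ in the coordinate $t$.

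Near a branch section, $u^e$ differs by a unit from $t$, $t-1$ or $1/t$. Over the completed maximal unramified extension of $F$, the splitting field of the fiber is thus generated by an $e$-th root of an element of valuation $n$, and inertia acts through the stabilizer. This proves Part 1. For Part 2, note that points of ${\cal S}_\ell(\overline{\F}_p)$ with the same image in $\PP^1$ lie in one $H_\ell$-orbit, so that their surfaces are isogenous. \qed

\medskip
At the primes $2$ and $3$ we need no integral model. It suffices to know one unramified point.

\begin{lemma}\label{anchor}
There are coprime integers $m_0$, $n_0$ and an integer $N\ge1$ with the following properties.
\begin{enumerate}
\item We have $5\nmid m_0n_0$. For every prime $p\ge5$ the valuation $v_p(m_0)$ is divisible by $3$ and $v_p(n_0)$ is even.
\item Put $t_0=n_0/m_0$. If $p\in\{2,3\}$, $F$ is a finite extension of $\Q_p$ and $t\in t_0+p^N\O_F$, then $t\ne0,1$ and $r_{t,5}$ is unramified.
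\end{enumerate}
\end{lemma}

{\em Proof.} The field $k=\Q(\sqrt{-19})$ has class number one, and $2$ and $3$ are inert in it. By Eichler's theory of optimal embeddings, $S$ has four points with complex multiplication by $\O_k$, and $W$ permutes them transitively. Their common image $t_0\in S^*$ is rational. It is not elliptic, since $k$ does not occur in the table above. Write $t_0=n_0/m_0$ in lowest terms.

We embed $\O_k$ in $\O_B$ and apply Shimura's reciprocity law. Every finite idele of $k$ has the form $\alpha u$ with $\alpha\in k^\times$ and $u\in\hat\O_k^\times$. Its Artin symbol acts on the fiber over $t_0$ through the image of $u^{\pm1}$ in ${\cal K}$. A local unit at a place prime to $5$ has trivial image in $\PGL(2,\Z_5)$, so $r_{t_0,5}|_{G_k}$ is unramified outside $5$. Consequently $r_{t_0,5}$ is unramified at $2$ and $3$, and inertia at any $p\ge7$ has image of order at most two. Part 1 of Lemma \ref{tame} gives $4\,|\,2v_p(n_0)$ and $6\,|\,2v_p(m_0)$ for $p\ge7$.

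The prime $5$ splits in $k$. So the reduction at $5$ of a surface above $t_0$ is isogenous to the square of an ordinary curve with endomorphism algebra $k$. By Part 2 of Lemma \ref{tame}, $t_0$ does not reduce to an elliptic point modulo $5$. Thus $5\nmid m_0n_0$.

Finally, $S_5\to S^*$ is finite and \'etale near $t_0$. For $p=2,3$, the inverse function theorem shows that over a small rigid analytic disc around $t_0$ it is isomorphic to the constant covering with the same fiber. Hence $r_{t,5}$ is unramified modulo $5$ for all $t$ in this disc, and therefore unramified. \qed

\subsection{From quadratic points to cohomology classes}

\begin{proposition}\label{main}
Let $K$ be an imaginary quadratic field and $t\in K\setminus\Q$. Assume the following.
\begin{enumerate}
\item[(a)] The norms of $t$ and $t-1$ are squares in $\Q$.
\item[(b)] The point $t$ is regular at every finite place $v\nmid6$.
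\item[(c)] We have $t\in t_0+6^N\O_{K_v}$ for all $v\,|\,6$.
\item[(d)] The prime $5=\prim\bar\prim$ splits in $K$. The point $t$ reduces to $\infty$ at $\prim$, and to $0$ or $1$ at $\bar\prim$.
\end{enumerate}
Then there is a non-lifted $\Pi_t\in\Autf(K)$ with $k_\prim(\Pi_t)=\Q$. The field $k_{\bar\prim}(\Pi_t)$ is $\Q(\sqrt{-1})$ if $t$ reduces to $0$ at $\bar\prim$, and $\Q(\sqrt{-6})$ if it reduces to $1$. In particular $\nl(K)\ge2$.
\end{proposition}

{\em Proof.} By Lemmas \ref{tame} and \ref{anchor}, the representation $r_{t,5}$ is unramified outside $5$, and $r_{t,7}$ is unramified above $5$.

{\em The field of definition.} If $\alpha\in K\setminus\Q$ has norm $n^2$ with $n\in\Q$, then
\[
(\alpha+n)^2=\alpha(\alpha+\bar\alpha+2n),
\]
so that $\alpha\in\Q^\times K^{\times2}$. By (a), the field
\[
L=K\left(\sqrt{c_0t},\sqrt{c_1(t-1)},\sqrt{-1}\right)
\]
is therefore multiquadratic over $\Q$. It is unramified at $5$, by (d), (\ref{funcfield}) and Lemma \ref{tame}. By Jordan's theorem there is a QM surface $A$ over $L$ that lies above $t$.

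{\em Modularity over $L$.} Let $w$ be a place of $L$ above $5$. Inertia at $w$ acts under $\sigma_{A,7}$ by scalars of determinant one, that is by $\pm1$. By the criterion of N\'eron, Ogg and Shafarevich, $A$ or a quadratic twist of $A$ has good reduction over $L_w$. Since $\O_B\otimes\Z_5\simeq M_2(\Z_5)$, its $5$-divisible group is the square of a group of height two and dimension one. By (d) and Part 2 of Lemma \ref{tame}, this group is supersingular for $w\,|\,\prim$ and ordinary for $w\,|\,\bar\prim$. Proposition \ref{modular} shows that $\sigma_{A,5}$ is automorphic and surjective modulo $5$. In particular, $A$ is not of CM type.

{\em Descent to $K$.} By Tate's theorem $H^2(G_K,\Q/\Z)=0$ (see \cite[\S6]{Serre77}), the representation $r_{t,5}$ lifts to $\GL(2,\overline{\Q}_5)$ with determinant of finite order. Twisting by the square root of the $(1+5\Z_5)$-valued part of $\varepsilon$, we get a lift $\rho$ such that $\varepsilon^{-1}\det\rho$ has finite order. Then $\rho|_{G_L}\simeq\sigma_{A,5}\otimes\psi$, and comparing determinants shows that $\psi$ has finite order. By Theorem \ref{descent} we have $\rho\simeq R_5(\Pi)$ for a weight zero representation $\Pi=\Pi_t$ over $K$.

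{\em The local components.} By compatibility and Tchebotarev's theorem, $R_7(\Pi)|_{G_L}$ is a twist of $\sigma_{A,7}$. After a conjugation, the projectivization of $R_7(\Pi)$ thus agrees with $r_{t,7}$ on the normal subgroup $G_L$ of $G_K$. The image of $G_L$ is open in $\PGL(2,\Z_7)$, so its centralizer in $\PGL(2,\overline{\Q}_7)$ is trivial. It follows that the two homomorphisms agree on $G_K$.

Now let $v$ be any finite place of $K$, and take $\ell=5$ if $v\nmid5$ and $\ell=7$ otherwise. The projectivization $r_{t,\ell}$ of $R_\ell(\Pi)$ is unramified at $v$. A power of the quotient of its Frobenius eigenvalues is a quotient of Frobenius eigenvalues of the potential reduction of $A$, and so has absolute value $1$. Lemma \ref{local} gives $\Pi\in\Autf(K)$. Together with Part 2 of Lemma \ref{tame}, it also gives the stated values of $k_\prim(\Pi)$ and $k_{\bar\prim}(\Pi)$.

The image of $\rho$ is not solvable, so $\Pi$ is not automorphically induced. The remaining assertions follow from Lemma \ref{separate} and Proposition \ref{dictionary}. \qed

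\section{Construction of quadratic points}\label{points}

It remains to find points that satisfy the hypotheses of Proposition \ref{main}. We first reformulate these hypotheses in terms of triples of integers, and then prove Theorems \ref{count} and \ref{maeda}.

\subsection{Admissible triples}

For integers $x$, $y$, $z$ put $s=x^2+y^2-z^2$ and
\begin{equation}
P(T)=x^2T^2-sT+y^2.
\end{equation}
Then
\begin{equation}\label{shift}
P(1+T)=x^2T^2+(x^2-y^2+z^2)T+z^2,
\end{equation}
and the discriminant of $P$ is
\begin{equation}\label{heron}
D=s^2-4x^2y^2=(x+y+z)(x+y-z)(x-y+z)(x-y-z).
\end{equation}
It is negative precisely when $|x|$, $|y|$, $|z|$ are the sides of a non-degenerate triangle.

For $(x,y,z)=(m_0,n_0,m_0-n_0)$ we have $P=(m_0T-n_0)^2$. By the continuity of roots we can therefore fix a power $Q>1$ of $6$ with the following property. For all triples congruent to this one modulo $Q$, both roots of $P$ are congruent to $t_0$ modulo $6^N$, $2$-adically and $3$-adically.

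\begin{definition}
The triple $(x,y,z)$ is {\em admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(T1)] $D<0$.
\item[(T2)] $x=m_0a^3$ and $y=n_0b^2$ for integers $a$ and $b$.
\item[(T3)] No prime $p\ge5$ divides both $xy$ and $s$, or both $z$ and $x^2-y^2$.
\item[(T4)] $(x,y,z)\equiv(m_0,n_0,m_0-n_0)\pmod Q$.
\item[(T5)] $5$ divides both $x$ and $yz$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{triple}
Let $(x,y,z)$ be admissible and let $t$ be a root of $P$. Then $K=\Q(\sqrt D)$ and $t$ satisfy the hypotheses of Proposition \ref{main}. At $\bar\prim$ the point $t$ reduces to $0$ if $5\,|\,y$ and to $1$ if $5\,|\,z$.
\end{lemma}

{\em Proof.} The norms of $t$ and $t-1$ are $(y/x)^2$ and $(z/x)^2$, which gives (a). Condition (c) follows from (T4).

Let $p\ge5$. If $p\nmid xy$, both roots of $P$ are units at $p$. If $p\,|\,xy$, then $s$ is a unit, and the Newton polygon shows that the roots have $p$-adic valuations $2v_p(y)$ and $-2v_p(x)$. By (T2) and Lemma \ref{anchor}, these are divisible by $4$ and $6$, respectively. If a root reduces to $1$, then $p\,|\,z$. The middle coefficient in (\ref{shift}) is then a unit, so that root minus $1$ has valuation $2v_p(z)$. This proves (b).

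Modulo $5$ we have $D\equiv s^2\not\equiv0$ and $P\equiv-sT+y^2$. So $5$ splits in $K$, one root reduces to $\infty$, and the other reduces to $y^2/s$. The latter is $0$ if $5\,|\,y$ and $1$ if $5\,|\,z$. \qed

\subsection{The number of fields}

We now prove Theorem \ref{count}. Fix an integer $M\ge24$ that exceeds all prime divisors of $m_0n_0$. For large $H$ consider the triples $(x,y,z)=(m_0a^3,n_0b^2,z)$ with
\[
H\le|x|,\,|y|,\,|z|\le\tfrac32H,\qquad a,b,z>0,
\]
subject to the congruences
\[
(a,b,z)\equiv(1,1,m_0-n_0)\pmod Q,\qquad (a,b,z)\equiv(0,0,1)\pmod p
\]
for all primes $p$ with $5\le p\le M$. The variables $a$, $b$, $z$ run independently through arithmetic progressions of lengths
\[
l_a\asymp H^{1/3},\qquad l_b\asymp H^{1/2},\qquad l_z\asymp H.
\]
The number of triples is $V=l_al_bl_z\asymp H^{11/6}$. All of them satisfy (T1), (T2), (T4) and (T5).

We discard the triples for which $p^2\,|\,D$ for some prime $p\ge5$. Since $D\equiv1\pmod p$ for $5\le p\le M$, such a prime exceeds $M$. Either $p^2$ divides one of the four factors in (\ref{heron}), or $p$ divides two of them. The possibilities, with a bound for the number of triples in each case, are as follows.
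\begin{center}
\begin{tabular}{|l|l|l|}
\hline
condition & range of $p$ & number of triples at most\\
\hline
$p^2$ divides a factor & $p\ll H^{1/2}$ & $4\,l_al_b\,(l_z/p^2+1)$\\
$p\,|\,a$ and $z\equiv\pm y\pmod p$ & $p\ll H^{1/3}$ & $2\,l_b\,(l_a/p+1)(l_z/p+1)$\\
$p\,|\,b$ and $z\equiv\pm x\pmod p$ & $p\ll H^{1/2}$ & $2\,l_a\,(l_b/p+1)(l_z/p+1)$\\
$p\,|\,z$ and $y\equiv\pm x\pmod p$ & $p\ll H$ & $4\,l_a\,(l_b/p+1)(l_z/p+1)$\\
\hline
\end{tabular}
\end{center}
In the last line we use that, for given $a$, the congruence $n_0b^2\equiv\pm x$ has at most four solutions modulo $p$. Summing over $p>M$, we find that at most
\[
\frac{12V}{M}+O(H^{3/2}\log H)
\]
triples are discarded. So $\gg H^{11/6}$ triples remain.

If (T3) failed at $p$, then $p^2$ would divide
\[
D=s^2-4x^2y^2=(x^2-y^2+z^2)^2-4x^2z^2.
\]
The remaining triples are therefore admissible. By Lemma \ref{triple} and Proposition \ref{main}, each gives a field $K=\Q(\sqrt D)$ with $\nl(K)\ge2$ and $|D_K|\le4|D|\le4(5H)^4$.

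The field determines $D$ up to a square composed of the primes $2$ and $3$, which leaves $O(\log^2H)$ possibilities. By the divisor bound, each value of $D$ admits $O(H^\delta)$ factorizations (\ref{heron}), and the four factors determine the triple. We obtain $\gg H^{11/6-2\delta}$ distinct fields. The theorem follows on taking $X=4(5H)^4$. \qed

\subsection{Fields with two orbits}

To prove Theorem \ref{maeda}, we construct pairs of admissible triples with the same discriminant. Let $a,b,\mu,\nu$ be variables, and put $\xi=m_0a^3$, $\eta=n_0b^2$ and
\[
f=\tfrac14(\mu^4-\nu^4)(\mu^2+\mu\nu+\nu^2),\qquad g=(\mu^4-\mu^2\nu^2+\nu^4)(\mu^2-\mu\nu+\nu^2).
\]
Then $4fg=\mu^{12}-\nu^{12}$. Define
\begin{equation}\label{pair}
\begin{aligned}
(x,y,z)&=\left(\xi\mu^6,\ \eta\nu^6,\ (\xi-\eta)g+(\xi+\eta)f\right),\\
(x',y',z')&=\left(\xi\nu^6,\ \eta\mu^6,\ (\xi-\eta)g-(\xi+\eta)f\right).
\end{aligned}
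\end{equation}
We have $xy=x'y'$ and
\[
z^2-z'^2=(\xi^2-\eta^2)(\mu^{12}-\nu^{12})=x^2+y^2-x'^2-y'^2.
\]
So the two triples have the same $s$ and the same $D$. They are interchanged by $\mu\leftrightarrow\nu$. We shall repeatedly use their values at $(\mu,\nu)=(0,1)$, which are
\begin{equation}\label{special}
\left(0,\eta,\frac{3\xi-5\eta}{4}\right),\qquad \left(\xi,0,\frac{5\xi-3\eta}{4}\right),\qquad s=\frac{3}{16}(3\eta-\xi)(3\xi-\eta).
\end{equation}

\begin{lemma}\label{coprime}
Each of the pairs $(xy,s)$, $(z,x^2-y^2)$ and $(z',x'^2-y'^2)$ consists of coprime elements of $\Q[a,b,\mu,\nu]$.
\end{lemma}

{\em Proof.} The product $xy$ is a monomial. By (\ref{special}) none of $a$, $b$, $\mu$ divides $s$, and by symmetry $\nu$ does not either. The polynomials $x\pm y=m_0a^3\mu^6\pm n_0b^2\nu^6$ are irreducible, as one sees by regarding them as quadratic polynomials in $b$. By (\ref{special}) they do not divide $z$. The third pair follows by symmetry. \qed

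\medskip
We also need Ekedahl's sieve, in the form of \cite[Lemma 5.1]{Poonen}. Let two polynomials with integer coefficients be coprime over $\Q$. Consider the integer points at which their values have a common prime factor greater than $M'$. The upper density of this set tends to zero as $M'\to\infty$. Here densities are taken over boxes with a corner at the origin whose side lengths tend to infinity independently of each other.

\medskip
{\em Proof of Theorem \ref{maeda}.} We arrange the conditions of admissibility for both triples in (\ref{pair}). Condition (T2) holds by construction.

{\em The real place.} In (\ref{special}) the value of $s$ is positive for $\eta=\xi\ne0$ and negative for $\eta=4\xi\ne0$. For $\nu=1$ and small $\mu>0$ there are therefore non-zero real numbers $a$, $b$ with $s=0$. At this point $D=-4x^2y^2<0$. Choose a small box around it, disjoint from the coordinate hyperplanes, on which $D<0$. Let ${\cal B}_R$ be its image under
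\[
(a,b,\mu,\nu)\mapsto(R^2a,R^3b,R\mu,R\nu).
\]
By homogeneity, (T1) holds on ${\cal B}_R$ for all $R>0$.

{\em The primes $2$ and $3$.} We require $(a,b,\mu,\nu)\equiv(1,1,1,1)\pmod{4Q}$. Then $f$ is an integer divisible by $Q$, and $g\equiv1\pmod Q$. So both triples are integral and satisfy (T4).

{\em The primes $5\le p\le M$,} where $M$ is a large constant. We require $(\mu,\nu)\equiv(0,1)\pmod p$. We also require $(a,b)\equiv(0,1)\pmod p$ if $p\nmid n_0$, and $(a,b)\equiv(1,0)\pmod p$ otherwise. Then $p$ divides exactly one of $\xi$ and $\eta$, and (\ref{special}) shows that $p\nmid s$. If $p$ divided both $z$ and $x^2-y^2$, it would divide $x$, $y$ and $z$, and hence $s$. The same applies to the second triple, so (T3) holds at $p$. Since $D\equiv s^2\pmod p$, the prime $p$ splits in $\Q(\sqrt D)$.

For $p=5$ we have $5\nmid n_0$ and thus $5\,|\,\xi$. By (\ref{special}),
\begin{equation}\label{five}
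x\equiv z\equiv0,\qquad x'\equiv y'\equiv0\pmod5.
\end{equation}
In particular, (T5) holds for both triples.

{\em The primes $p>M$.} By Lemma \ref{coprime}, condition (T3) at $p$ excludes only $O(p^2)$ of the $p^4$ residue classes. Take $M$ so large that the sum of the excluded proportions over all $p>M$ is less than $1/2$. Then, for every $M'$, the integer points of ${\cal B}_R$ that satisfy the congruences above, and (T3) at all primes up to $M'$, have a density as $R\to\infty$ which is at least a positive constant independent of $M'$. The box ${\cal B}_R$ occupies a fixed proportion of a box with a corner at the origin. So for large $M'$, Ekedahl's sieve shows that a positive proportion of these points satisfy (T3) at all primes.

We have found two admissible triples with the same field $K=\Q(\sqrt D)$. Let $\Pi$ and $\Pi'$ be the non-lifted representations provided by Lemma \ref{triple} and Proposition \ref{main}. By (\ref{five}), their pairs of fields at the places above $5$ are
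\[
\{\Q,\Q(\sqrt{-6})\}\qquad\mbox{and}\qquad\{\Q,\Q(\sqrt{-1})\}.
\]
By Lemma \ref{separate}, they are not related by any combination of twisting, $\Aut(\C)$ and the automorphism of $K$. Moreover $\Pi$, $\Pi^c$, $\Pi'$ and $\Pi'^c$ lie in four different twist classes, so that $\nl(K)\ge4$.

Finally, all primes between $5$ and $M$ split in $K$. Since $M$ can be taken arbitrarily large, infinitely many fields are obtained. \qed

\end{document}
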